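# Quantized Kleinian singularities up to isomorphism, Morita equivalence and derived equivalence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the noncommutative deformations $\mathcal O^\lambda$ of Kleinian singularities up to isomorphism, Morita equivalence and derived equivalence, in all ADE types and for all parameters. We also show that in types D and E every isomorphism is filtered. This gives the automorphism groups in type E and proves the remaining case of a conjecture of Castellan.

## 1. Introduction

Algebras, isomorphisms and equivalences are $\mathbb C$-linear unless stated otherwise. For a noetherian algebra $A$, let $\operatorname{mod}A$ be the category of finitely generated left modules and $D^b(A)$ its bounded derived category. A derived equivalence is a triangle equivalence between such categories.

Let $Q$ be an extended Dynkin quiver without loops, with vertex set $I$ and extending vertex $0$. Give $L=\mathbb Z^I$ the Cartan form $(\epsilon_i,\epsilon_j)=c_{ij}$. Its radical is $\mathbb Z\delta$, where $\delta_0=1$. The real roots and the finite root system are
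$$R=\{\beta\in L:(\beta,\beta)=2\},\qquad \Phi=\{\alpha\in R:\alpha_0=0\},$$
and $R=\Phi+\mathbb Z\delta$. Let $W$ be the Weyl group of $\Phi$.

A *parameter* is an additive map $\lambda:L\to\mathbb C$ with $\lambda(\delta)=1$. It is determined by its restriction to $\mathbb Z\Phi$, an element of $\mathfrak h=\operatorname{Hom}(\mathbb Z\Phi,\mathbb C)$. Put $\lambda_i=\lambda(\epsilon_i)$. Crawley-Boevey and Holland [CBH] defined
$$\Pi^\lambda=\mathbb C\overline Q\Big/\Big(\sum_{a\in Q}[a,a^*]-\sum_i\lambda_ie_i\Big),\qquad \mathcal O^\lambda=e_0\Pi^\lambda e_0 .$$
The $\mathcal O^\lambda$ are exactly the filtered quantizations of the Kleinian singularity of type $\Phi$ ([Bo] in type D, [Lo] in general).

### Previous results

*Isomorphisms.* In type D, Boddington [Bo] identified $\mathcal O^\lambda$ with an explicit algebra $D(q)$ and classified the $\mathcal O^\lambda$ as filtered algebras. Losev [Lo] classified filtered isomorphisms for all conical symplectic singularities. Without the filtration, the problem was solved in type A by Bavula and Jordan [BJ] and in type D by Levy [Le].

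Castellan [Ca] conjectured that the groupoid of isomorphisms between the quantizations of a Kleinian singularity is isomorphic to the groupoid of Poisson isomorphisms between its filtered Poisson deformations. He proved this in types A and D.

*Morita equivalence.* Hodges solved the problem in type $A_1$ [H1] and posed it in type A [H2]. Richard and Solotar [RS] found a necessary condition. The best results I know are those of Tikaradze [Ti]. He solved the problem in type A when $\lambda(\alpha)\notin\mathbb Z$ for all $\alpha\in\Phi$, and in all types when the parameter has algebraically independent coordinates.

### New results

Let $Q'$ be a second extended Dynkin quiver, with data $L',\delta',R',\Phi'$ and a parameter $\mu$. Call an isomorphism of root systems $\sigma:\Phi\to\Phi'$ *integral* if $\mu(\sigma\alpha)-\lambda(\alpha)\in\mathbb Z$ for all $\alpha\in\Phi$. The function $\operatorname{sgn}$ takes the values $-1,0,1$.

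**Theorem 1.** Let $\lambda,\mu$ be arbitrary parameters.

(a) $\mathcal O^\lambda\cong\mathcal O^\mu$ as algebras if and only if some isomorphism $\sigma:\Phi\to\Phi'$ satisfies $\mu(\sigma\alpha)=\lambda(\alpha)$ for all $\alpha\in\Phi$.

(b) $\mathcal O^\lambda$ and $\mathcal O^\mu$ are Morita equivalent if and only if some integral $\sigma$ satisfies $\operatorname{sgn}\mu(\sigma\alpha)=\operatorname{sgn}\lambda(\alpha)$ for all $\alpha\in\Phi$ with $\lambda(\alpha)\in\mathbb Z$.

(c) $\mathcal O^\lambda$ and $\mathcal O^\mu$ are derived equivalent if and only if some integral $\sigma$ satisfies $\mu(\sigma\alpha)=0\Leftrightarrow\lambda(\alpha)=0$ for all $\alpha\in\Phi$.

(d) $\Pi^\lambda$ and $\Pi^\mu$ are Morita equivalent if and only if they are derived equivalent, if and only if an integral $\sigma$ exists.

**Theorem 2.** In types D and E, every algebra isomorphism $\mathcal O^\lambda\to\mathcal O^\mu$ preserves the filtrations. The group $\operatorname{Aut}\mathcal O^\lambda$ is the stabilizer of $W\lambda\in\mathfrak h/W$ in the automorphism group of the Dynkin diagram. Castellan's conjecture holds for every Kleinian singularity.

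Thus $\operatorname{Aut}\mathcal O^\lambda$ is trivial in types $E_7$ and $E_8$. In type $E_6$ it is $\mathbb Z/2$ if $-\lambda\in W\lambda$ in $\mathfrak h$, and trivial otherwise.

To my knowledge, Theorems 1(a) and 2 are new in type E, and the classifications (b)–(d) are new outside the cases listed above. The main point is necessity. Sufficiency comes from known reflection functors and tilting ideals.

**Type D.** Write $q(x)=\prod_{i=1}^n(x+\frac12-t_i)$, and similarly $q'$. Under Boddington's isomorphism $D(q)\cong\mathcal O^\lambda$, the values of $\lambda$ on $\Phi$ are $\pm t_i\pm t_j$ for $i\ne j$. Let $n\ge5$. Then $D(q)$ and $D(q')$ are Morita equivalent if and only if, after a signed permutation of the $t'_i$:

- $t'-t\in\mathbb Z^n\cup(\frac12+\mathbb Z)^n$; and
- for $i\neq j$, the numbers $t_i\pm t_j$ and $t_i'\pm t_j'$ have the same sign whenever they are integers.

For derived equivalence, the second condition becomes that these numbers vanish simultaneously. For $n=4$ one also allows triality.

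**Type A.** For the generalized Weyl algebra of $\prod_i(h-t_i)$, the values of $\lambda$ on $\Phi$ are $t_i-t_j$. So (b) answers Hodges' question for all polynomials. For example, $t=(0,0,1,2)$ and $t'=(0,1,1,2)$ give algebras that are derived equivalent but not Morita equivalent.

**Method.** The Hattori–Stallings trace, used in [H1, H2, BEG, RS, Ti], relates the two parameters by an invertible integer matrix. We show that this matrix is an isometry, because the class of the diagonal bimodule in $K_0(\Pi^\lambda\otimes(\Pi^\lambda)^{op})$ is the Cartan matrix. To cover all parameters, we compute the relations among traces by reduction modulo a prime, and we recover $\Pi^\lambda$ from the Cohen–Macaulay $\mathcal O^\lambda$-modules.

## 2. Known facts

Write $\Pi=\Pi^\lambda$, $A=\mathcal O^\lambda$ and $M=e_0\Pi$. Write $\Pi',A',M'$ for the same objects attached to $(Q',\mu)$. Let $\Gamma\subset SL_2(\mathbb C)$ be the finite group with McKay graph $Q$, and let $s_i$ be the simple reflections of $L$.

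**(F1)** [CBH, §§1–3]. Regard $\lambda$ as the central element of $\mathbb C\Gamma$ with trace $\lambda_i$ on the $i$-th irreducible representation. Put
$$H=(\mathbb C\langle x,y\rangle*\Gamma)/(xy-yx-\lambda).$$
Then $\operatorname{gr}H=\mathbb C[x,y]*\Gamma$. There is a filtered isomorphism $\Pi\cong fHf$, for a full idempotent $f\in\mathbb C\Gamma$, which sends $e_0$ to the averaging idempotent $e$.

In particular, $\operatorname{gr}A=\mathbb C[x,y]^\Gamma$. The algebra $\operatorname{gr}\Pi=\Pi^0$ is finite over a central copy of this ring, and $e_0\Pi e_i$ has rank $\delta_i$ over $A$. The algebra $\Pi/\Pi e_0\Pi$ is finite-dimensional. Up to isomorphism fixing the $e_i$, $\Pi$ is independent of the orientation of $Q$.

**(F2)** [CBK, Proposition 2.4, Theorem 2.7]. There is a projective bimodule resolution
$$0\to\bigoplus_i\Pi e_i\otimes e_i\Pi\to\bigoplus_{a\in\overline Q}\Pi e_{h(a)}\otimes e_{t(a)}\Pi\to\bigoplus_i\Pi e_i\otimes e_i\Pi\to\Pi\to0,$$
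so $\Pi$ has global dimension at most $2$. The same holds for $\Pi^0$.

**(F3)** [CBH, §5], [CBK, Theorem 1.2]. Let $k$ be any field and $\nu:L\to k$ any additive map. If $\nu_i\neq0$, there is a Morita equivalence from $\Pi^\nu$ to $\Pi^{\nu s_i}$ over $k$. It acts on dimension vectors by $s_i$ and commutes with the functors $Z\mapsto e_jZ$ for $j\ne i$.

**(F4)** We have $\operatorname{End}_A(M)^{op}=\Pi$, by (F1) and [EG, Theorem 1.5]. The algebra $A$ has finite injective dimension on both sides, and $\operatorname{Ext}^{>0}_A(M,A)=0$. These last two statements lift from the associated graded objects: $\operatorname{gr}A$ is Gorenstein and $\operatorname{gr}M$ is maximal Cohen–Macaulay.

**(F5)** [Bu]. Put $\operatorname{CM}A=\{N\in\operatorname{mod}A:\operatorname{Ext}_A^{>0}(N,A)=0\}$. High syzygies lie in $\operatorname{CM}A$. Every object of $\operatorname{CM}A$ embeds in a finitely generated projective module with cokernel in $\operatorname{CM}A$. The stable category of $\operatorname{CM}A$ is equivalent to $\mathcal S=D^b(A)/\operatorname{perf}A$. The localization map
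$$\operatorname{Hom}_{D^b(A)}(U,V[n])\to\operatorname{Hom}_{\mathcal S}(U,V[n])$$
is bijective for $n\gg0$, and for all $n\geq1$ if $U,V\in\operatorname{CM}A$.

## 3. Derived invariants of $\Pi^\lambda$

**Lemma 3.** The group $K_0(\Pi)$ is free on the classes $[\Pi e_i]$. The group $K_0(\Pi\otimes\Pi^{op})$ is free on the classes $[\Pi e_i\otimes e_j\Pi]$.

*Proof.* The associated graded algebras are $\Pi^0$ and $\Pi^0\otimes(\Pi^0)^{op}$. They are noetherian by (F1). They have finite global dimension by (F2), using the tensor product of two resolutions in the second case. Their degree zero parts are the semisimple algebras $\mathbb C^I$ and $\mathbb C^{I\times I}$. Under these hypotheses, Quillen's theorem [Qu, §6, Theorem 7] says that the inclusion of the degree zero part induces an isomorphism on $K_0$. ∎

**Lemma 4.** Let $b:L\to\mathbb C$ be additive. Then $\sum_i b_ie_i\in[\Pi,\Pi]$ if and only if $b\in\mathbb C\lambda$.

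*Proof.* The defining relation gives the "if" direction.

For the converse, first consider any field $k$ and any additive $\nu:L\to k$. Let $L_\nu\subset L$ be the subgroup generated by dimension vectors of finite-dimensional $\Pi^\nu$-modules. We claim that
$$\beta\in R,\ \nu(\beta)=0\quad\Longrightarrow\quad\beta\in L_\nu.\tag{1}$$
We have $L_{\nu s_i}=s_iL_\nu$ for every $i$. If $\nu_i\ne0$, this is (F3). If $\nu_i=0$, it holds because $\nu s_i=\nu$ and $\epsilon_i\in L_\nu$. Now write $\beta=w\epsilon_i$ with $w$ a product of simple reflections. Then $(\nu w)_i=0$, so $\epsilon_i\in L_{\nu w}=w^{-1}L_\nu$. This proves (1).

Suppose $\sum b_ie_i\in[\Pi,\Pi]$. Subtracting $b(\delta)\lambda$, we may assume $b(\delta)=0$. Suppose for contradiction that some $b_j\neq0$.

In $\mathbb C\overline Q$, write $\sum b_ie_i$ as a finite sum of commutators and two-sided multiples of the defining relation. Let $B\subset\mathbb C$ be the ring generated by all coefficients in this identity, the $\lambda_i$, the $b_i$, and $b_j^{-1}$.

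There is a ring homomorphism $B\to\mathbb F_p$ for some prime $p$. Indeed, the Nullstellensatz gives a homomorphism $B\to\mathbb Z[\theta,1/N]$ with $\theta$ an algebraic integer. The minimal polynomial of $\theta$, like every nonconstant integer polynomial, has a root modulo infinitely many primes.

Denote reduction to $\mathbb F_p$ by a bar. Taking traces in the reduced identity shows that $\bar b$ vanishes on $L_{\bar\lambda}$. Since $\bar\lambda_j$ lies in the prime field and $\bar\lambda(\delta)=1$, there is an integer $m$ with $\bar\lambda(\epsilon_j+m\delta)=0$. By (1),
$$0=\bar b(\epsilon_j+m\delta)=\bar b_j.$$
This is impossible, since $b_j$ is a unit of $B$. ∎

Identify $K_0(\Pi)$ with $\operatorname{Hom}(L,\mathbb Z)$ by $[\Pi e_i](\beta)=\beta_i$. For a complex $Z$ with finite-dimensional cohomology, put $\underline\dim Z=\sum_n(-1)^n\underline\dim H^n(Z)$.

**Proposition 5.** Let $F:D^b(\Pi')\to D^b(\Pi)$ be an equivalence and put $T_i=F(\Pi'e_i)$. Define $g:L\to L'$ by $(g\beta)_i=[T_i](\beta)$. Then $g$ is a bijective isometry, and for some $\eta\in\{\pm1\}$,
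$$g\delta=\eta\delta',\qquad \mu g=\eta\lambda.$$
If $Z\in D^b(\Pi)$ has finite-dimensional cohomology, so does $F^{-1}Z$, and $\underline\dim F^{-1}Z=g\,\underline\dim Z$. If $F$ is a Morita equivalence, then $\eta=1$.

*Proof.* Write $[T_i]=\sum_kg_{ik}[\Pi e_k]$. The map $g$ is the transpose of $K_0(F)$, so it is bijective.

By Rickard's theorems [Ri], there is a two-sided tilting complex $X$ of $\Pi$-$\Pi'$-bimodules with $Xe_i\cong T_i$. Its inverse is $X^\vee=\operatorname{RHom}_\Pi(X,\Pi)$, and $e_jX^\vee\cong T_j^\vee$. The exact functor $X\otimes^{\mathbf L}_{\Pi'}(-)\otimes^{\mathbf L}_{\Pi'}X^\vee$ on bimodules sends
$$\Pi'\mapsto\Pi,\qquad \Pi'e_i\otimes e_j\Pi'\mapsto T_i\otimes T_j^\vee .$$
Apply it to the resolution (F2) of $\Pi'$ and compare with the resolution of $\Pi$. In $K_0(\Pi\otimes\Pi^{op})$ we obtain
$$\sum_{k,l}c_{kl}[\Pi e_k\otimes e_l\Pi]=[\Pi]=\sum_{i,j}c'_{ij}[T_i\otimes T_j^\vee]=\sum_{i,j,k,l}c'_{ij}g_{ik}g_{jl}[\Pi e_k\otimes e_l\Pi].$$
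By Lemma 3, $c_{kl}=\sum_{i,j}c'_{ij}g_{ik}g_{jl}$. So $g$ is an isometry. It preserves radicals, whence $g\delta=\eta\delta'$ with $\eta=\pm1$.

The algebra $\Pi'$ acts on the perfect complex $F(\Pi')$ in the homotopy category. The alternating sum of Hattori–Stallings traces is homotopy invariant and kills commutators. It therefore defines a linear map
$$\Pi'/[\Pi',\Pi']\to\Pi/[\Pi,\Pi],\qquad e_i\mapsto\sum_kg_{ik}e_k .$$
The element $\sum\mu_ie_i$ is zero in the source, so $\mu g\in\mathbb C\lambda$ by Lemma 4. Evaluating at $\delta$ gives $\mu g=\eta\lambda$.

The assertion about $Z$ follows from $e_iH^n(F^{-1}Z)=\operatorname{Hom}(T_i,Z[n])$. Finally, if $F$ is a Morita equivalence, then $T_0$ is a module, and (F1) gives $\eta=[T_0](\delta)=\operatorname{rank}_Ae_0T_0\ge0$. ∎

## 4. Lifting equivalences from $\mathcal O^\lambda$ to $\Pi^\lambda$

The following is Auslander's standard argument.

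**Lemma 6.** We have $\operatorname{CM}A=\operatorname{add}M$. Hence $\operatorname{Hom}_A(M,-)$ is an equivalence $\operatorname{CM}A\to\operatorname{proj}\Pi$ sending $A$ to $\Pi e_0$.

*Proof.* By (F4), $\operatorname{add}M\subset\operatorname{CM}A$, and the functor identifies $\operatorname{add}M$ with $\operatorname{proj}\Pi$. Note that $A=Me_0\in\operatorname{add}M$.

Given $N\in\operatorname{CM}A$, use (F5) to choose an exact sequence $0\to N\to P^0\to P^1$ with $P^0,P^1\in\operatorname{proj}A$. Then $\operatorname{Hom}_A(M,N)$ is the kernel of a map in $\operatorname{proj}\Pi$. It is finitely generated and projective, because $\Pi$ is noetherian of global dimension at most $2$. So $N=e_0\operatorname{Hom}_A(M,N)\in\operatorname{add}M$. ∎

The next result is an analogue of a theorem of Pan [Pa] on Artin algebras.

**Proposition 7.** If $A'$ and $A$ are derived equivalent, there is an equivalence $F:D^b(\Pi')\to D^b(\Pi)$ taking $\operatorname{thick}(\Pi'e_0)$ onto $\operatorname{thick}(\Pi e_0)$. If they are Morita equivalent, $F$ can be chosen to be a Morita equivalence. If they are isomorphic, one can also arrange $F(\Pi'e_0)\cong\Pi e_0$.

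*Proof.* A Morita equivalence preserves projective modules and Cohen–Macaulay modules. So the last two cases follow from Lemma 6.

Let $E:D^b(A')\to D^b(A)$ be an equivalence, and abbreviate $D=D^b(A)$. We construct a tilting object in $\mathcal K=K^b(\operatorname{add}M)\simeq D^b(\Pi)$.

*Step 1: perfect complexes.* An object $U\in D$ is perfect if and only if, for each $V\in D$, we have $\operatorname{Hom}_D(U,V[n])=0$ for $n\gg0$. For the nontrivial direction take $V=M$. Then $\operatorname{Hom}_{\mathcal S}(U[-n],M)=0$ for large $n$. But $U[-n]\in\operatorname{add}M$ in $\mathcal S$, by (F5) and Lemma 6, so $U=0$ in $\mathcal S$.

Hence $E$ induces equivalences $\operatorname{perf}A'\to\operatorname{perf}A$ and $\mathcal S'\to\mathcal S$.

*Step 2: representatives.* Call a bounded complex in $\operatorname{CM}A$ *special* if its terms outside degree $0$ are projective. Every object of $D$ is isomorphic to a special complex.

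To see this, truncate a projective resolution far to the left. All terms are then projective except for one Cohen–Macaulay term $U^m$, with $m<0$. Embed $U^m$ in a projective $P$ with Cohen–Macaulay cokernel. Replace $U^m\to U^{m+1}$ by the pushout map $P\to P\sqcup_{U^m}U^{m+1}$. The new complex is quasi-isomorphic to the old one, and its exceptional term is in degree $m+1$. Repeat until degree $0$ is reached.

Since $M'=A'\oplus M'(1-e_0)$, we can represent $E(M')$ by a special complex $X=T\oplus X_1$, where $T\in K^b(\operatorname{proj}A)$ represents $E(A')$. Put $N=X^0$.

*Step 3: self-extensions.* For special complexes $U,V$, let $C(U,V)$ be the cone of $\operatorname{Hom}_A^\bullet(U,V)\to\operatorname{RHom}_A(U,V)$. We make this functorial by using the bar resolution. The groups $\operatorname{Ext}_A^{>0}(U^i,V^j)$ vanish unless $i=j=0$. Filtering by brutal truncations therefore gives
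$$H^nC(U,V)=\begin{cases}\operatorname{Ext}^n_A(U^0,V^0)&n\ge1,\\0&n\le0.\end{cases}$$
There is a long exact sequence
$$\cdots\to\operatorname{Hom}_{\mathcal K}(U,V[n])\to\operatorname{Hom}_D(U,V[n])\xrightarrow{\rho_n}H^nC(U,V)\to\cdots\tag{2}$$

Fix $n\geq1$. We claim that $\rho_n$ is bijective for the pair $(X,X)$. Let $X_+$ and $X_-$ be the brutal truncations of $X$ in degrees $\ge0$ and $\le0$. There are chain maps
$$X\leftarrow X_+\to N,\qquad X\to X_-\leftarrow N.$$
They induce maps from the groups attached to $(X,X)$ and to $(N,N)$ to those attached to $(X_+,X_-)$. These maps are bijective on $H^nC$ and on morphisms in $\mathcal S$.

For $(X_+,X_-)$ and for $(N,N)$, the complex $\operatorname{Hom}^\bullet$ lies in degrees $\le0$, so $\rho_n$ is bijective. It follows that $\operatorname{Hom}_D(N,N[n])\to\operatorname{Hom}_D(X_+,X_-[n])$ is bijective. By (F5), the localization map is then bijective for $(X_+,X_-)$.

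Consequently, for $(X,X)$, both $\rho_n$ and the localization map are identified with
$$\operatorname{Hom}_D(X,X[n])\to\operatorname{Hom}_D(X_+,X_-[n]).$$
The localization map for $(X,X)$ is bijective, by Step 1 and (F5) applied to $M'$. This proves the claim.

Now (2) shows that $\operatorname{Hom}_{\mathcal K}(X,X[n])=0$ for $n\geq1$. For $n\le0$, it shows that this group equals $\operatorname{Hom}_{D^b(A')}(M',M'[n])$. Thus $X$ has no self-extensions of nonzero degree in $\mathcal K$, and $\operatorname{End}_{\mathcal K}(X)^{op}=\Pi'$, with $e_0$ the projection onto $T$.

*Step 4: generation.* By Step 1, $\operatorname{thick}(T)=K^b(\operatorname{proj}A)$. Hence the thick subcategory of $\mathcal K$ generated by $X$ contains $A$ and $N$. Since $\operatorname{add}M'=\mathcal S'$ and $N\cong E(M')$ in $\mathcal S$, we have $\operatorname{add}N=\mathcal S$. By (F5), this gives $M\in\operatorname{add}(N\oplus A)$ as a module.

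So $X$ is a tilting object of $\mathcal K$. Rickard's theorem [Ri] gives an equivalence $F:D^b(\Pi')\to\mathcal K$ with $F(\Pi'e_0)=T$, as required. ∎

## 5. Proof of Theorem 1

Put $R_\lambda=\{\beta\in R:\lambda(\beta)=0\}$ and $\Phi_\lambda=R_\lambda\cap\Phi$. A superscript $+$ denotes the roots lying in $\mathbb N^I$.

Let $\mathcal N_\lambda\subset\operatorname{mod}\Pi$ consist of the modules killed by $e_0$. They are finite-dimensional by (F1). Multiplication by $e_0$ induces an equivalence
$$\operatorname{mod}\Pi/\mathcal N_\lambda\simeq\operatorname{mod}A.\tag{3}$$

### 5.1. Reformulation

Call a bijective isometry $g:L\to L'$ *admissible* if $g\delta=\delta'$ and $\mu g=\lambda$. Since $L=\mathbb Z\Phi\oplus\mathbb Z\delta$, admissible isometries correspond bijectively to integral isomorphisms $\sigma$, through
$$g\alpha=\sigma\alpha+\big(\lambda(\alpha)-\mu(\sigma\alpha)\big)\delta'\qquad(\alpha\in\Phi).$$
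The elements of $R_\lambda$ are the roots $\alpha-\lambda(\alpha)\delta$ with $\alpha\in\Phi$ and $\lambda(\alpha)\in\mathbb Z$. The map $g$ sends such a root to $\sigma\alpha-\mu(\sigma\alpha)\delta'$. So the conditions in (a), (b), (c) say that there is an admissible $g$ satisfying, respectively:

- (a′) $(g\beta)_0=\beta_0$ for all $\beta\in L$;
- (b′) $\operatorname{sgn}(g\beta)_0=\operatorname{sgn}\beta_0$ for all $\beta\in R_\lambda$;
- (c′) $g\Phi_\lambda=\Phi'_\mu$.

### 5.2. Dominant parameters

As in [CBH, §7], order $\mathbb C$ lexicographically, real part first. Call a parameter $\nu$ *dominant* if all $\nu_i\succeq0$. When $\nu_i=0$, let $S_i$ be the $\Pi^\nu$-module of dimension vector $\epsilon_i$.

**Lemma 8.** There is a product $u$ of simple reflections with the following properties. Put $\nu=\lambda u^{-1}$ and $K=\{i:\nu_i=0\}$.

1. The parameter $\nu$ is dominant, and $uR_\lambda^+=R_\nu^+$. There is an equivalence $\operatorname{mod}\Pi^\lambda\to\operatorname{mod}\Pi^\nu$ acting by $u$ on dimension vectors.
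2. $R_\nu$ is a finite root system with base $\{\epsilon_i\}_{i\in K}$. The finite-dimensional simple $\Pi^\nu$-modules are the $S_i$ with $i\in K$.
3. $\mathcal N_\lambda$ corresponds to the Serre subcategory generated by $\{S_j\}_{j\in J}$, for a subset $J\subset K$. The roots $u^{-1}\epsilon_j$ with $j\in J$ form the base of $\Phi_\lambda^+$.

*Proof.* Since $\lambda(\delta)=1$, only finitely many positive roots have negative $\lambda$-value. If $\lambda_i\prec0$, replacing $\lambda$ by $\lambda s_i$ lowers their number by one. Also $s_iR_\lambda^+=R^+_{\lambda s_i}$, because $\epsilon_i\notin R_\lambda$. Iterating and using (F3) proves the first statement.

A vector in $\mathbb N^I$ killed by $\nu$ is supported on $K$, which is a proper subset of $I$. This applies to the roots in $R^+_\nu$. It also applies to dimension vectors of modules, by taking the trace of the defining relation. So finite-dimensional modules are modules over the undeformed preprojective algebra of the subquiver on $K$. That subquiver is a union of Dynkin quivers, so the algebra is graded and finite-dimensional, and its simples are the $S_i$. This proves the second statement.

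The finite-dimensional simple $\Pi^\lambda$-modules therefore have dimension vectors $\beta^i=u^{-1}\epsilon_i$ for $i\in K$, and these form the base of $R_\lambda^+$. Take $J=\{i:\beta^i_0=0\}$. Since every $\beta^i_0\ge0$, a root of $R_\lambda^+$ lies in $\Phi$ exactly when it is a sum of roots $\beta^j$ with $j\in J$. ∎

Put $\Lambda=\Pi^\nu$ and $W_K=\langle s_i:i\in K\rangle$. The next lemma uses the tilting ideals of [IR, BIRS, CBK].

**Lemma 9.** For each $w\in W_K$, there is an autoequivalence of $D^b(\Lambda)$ that sends $S_j$ to $S_{j'}$ whenever $j,j'\in K$ and $w\epsilon_j=\epsilon_{j'}$.

*Proof.* For $i\in K$, the ideal $\mathfrak a_i=\operatorname{Ann}S_i$ is a two-sided tilting complex by [CBK, Proposition 1.4]. For finite-dimensional $Z$, (F2) shows that $(\Lambda/\mathfrak a_i)\otimes^{\mathbf L}_\Lambda Z$ has dimension vector $(\epsilon_i,\underline\dim Z)\epsilon_i$. Hence $\mathfrak a_i\otimes^{\mathbf L}_\Lambda-$ acts on dimension vectors by $s_i$.

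Suppose an ideal $\mathfrak a$ is a two-sided tilting complex acting by $w$, and let $j\in K$ satisfy $w\epsilon_j>0$. As a right module, $\mathfrak a$ has projective dimension at most $1$ by (F2), and $\operatorname{Ext}^1(\mathfrak a,\mathfrak a)=0$. If $\mathfrak a\otimes_\Lambda S_j\ne0$, then $\mathfrak a$ surjects onto the dual right module $S_j^*$. Therefore
$$\operatorname{Tor}_1(\mathfrak a,S_j)^*=\operatorname{Ext}^1(\mathfrak a,S_j^*)=0.$$
So $\mathfrak a\otimes^{\mathbf L}_\Lambda S_j$ is concentrated in a single degree, $0$ or $-1$. Its dimension vector $w\epsilon_j$ is positive, so that degree is $0$. In particular, it is $S_{j'}$ when $w\epsilon_j=\epsilon_{j'}$.

Tensoring $0\to\mathfrak a_j\to\Lambda\to\Lambda/\mathfrak a_j\to0$ with $\mathfrak a$ now gives $\mathfrak a\otimes^{\mathbf L}_\Lambda\mathfrak a_j\cong\mathfrak a\mathfrak a_j$. This ideal is thus a two-sided tilting complex acting by $ws_j$. Since $w\epsilon_j>0$ means $\ell(ws_j)>\ell(w)$, induction on length, starting from $\mathfrak a=\Lambda$, supplies such an ideal for every $w\in W_K$. ∎

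### 5.3. Necessity

For (d), the map $\eta g$ of Proposition 5 is admissible. In the other cases, take $F$ from Proposition 7 and the corresponding $g,\eta$ from Proposition 5.

*Case (c).* The complexes with cohomology in $\mathcal N_\lambda$ form the right orthogonal of $\operatorname{thick}(\Pi e_0)$. Hence $F^{-1}$ takes them to complexes with cohomology in $\mathcal N_\mu$. By Lemma 8, each $\alpha\in\Phi_\lambda^+$ is the dimension vector of an object of $\mathcal N_\lambda$. Thus $(g\alpha)_0=0$, and so $g\Phi_\lambda\subset\Phi'_\mu$. Symmetry gives equality. So $\eta g$ satisfies (c′).

*Case (b).* Here $\eta=1$, and (c′) holds as above. By Lemma 8, each $\beta\in R_\lambda^+$ is the dimension vector of a module, hence so is $g\beta$. Thus $\beta_0$ and $(g\beta)_0$ are both nonnegative. They vanish simultaneously by (c′). This gives (b′).

*Case (a).* Here $\eta=1$ and $T_0\cong\Pi e_0$, which gives (a′).

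### 5.4. Sufficiency

*Case (a).* An isomorphism of root systems is an element of $W$ followed by an isomorphism of Dynkin diagrams. The latter extends to the extended diagrams, preserving $0$, and gives an algebra isomorphism by (F1). It remains to show $\mathcal O^\lambda\cong\mathcal O^{\lambda s_i}$ for $i\ne0$.

If $\lambda_i=0$, then $\lambda s_i=\lambda$. Otherwise the equivalence (F3) commutes with $Z\mapsto e_0Z$. It therefore preserves the representing object $\Pi e_0$, and hence its endomorphism algebra.

*Cases (b), (c), (d).* Let $g$ be admissible, satisfying (b′) or (c′) in the corresponding case. The Weyl group of $\Phi_\lambda$ fixes $\lambda$, $\delta$ and the coordinate $\beta\mapsto\beta_0$. In cases (b) and (c) we may therefore assume that $g\Phi_\lambda^+=\Phi'^+_\mu$. In case (b), this and (b′) give $gR_\lambda^+=R'^+_\mu$.

Apply Lemma 8 to both parameters, obtaining $(u,\nu,K,J)$ and $(u',\nu',K',J')$. The isometry $h=u'gu^{-1}$ satisfies $\nu'h=\nu$, so $hR_\nu=R'_{\nu'}$. Choose $w\in W_K$ such that $d=hw^{-1}$ takes $R_\nu^+$ onto $R'^+_{\nu'}$. In case (b), take $w=1$.

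We have $\nu'd=\nu$. By dominance, a root $\beta\in R$ is positive exactly when $\nu(\beta)\succ0$ or $\beta\in R_\nu^+$. Thus $d$ takes $R^+$ onto $R'^+$, and so is an isomorphism of extended Dynkin diagrams. Use it to identify $\Pi^{\nu'}$ with $\Lambda=\Pi^\nu$. Both $\Pi$ and $\Pi'$ are Morita equivalent to $\Lambda$, which proves (d).

After this identification $h=w$. In cases (b) and (c), Lemma 8(3) gives
$$w\{\epsilon_j\}_{j\in J}=\{\epsilon_j\}_{j\in J'}.$$
In case (b) this says $J=J'$. By (3), $\operatorname{mod}A$ and $\operatorname{mod}A'$ are then the same Serre quotient of $\operatorname{mod}\Lambda$.

For (c), recall that the bounded derived category of a Serre quotient is the corresponding Verdier quotient [Mi, Theorem 3.2]. So
$$D^b(A)\simeq D^b(\Lambda)/\operatorname{thick}\{S_j\}_{j\in J},\qquad D^b(A')\simeq D^b(\Lambda)/\operatorname{thick}\{S_j\}_{j\in J'}.$$
The autoequivalence of Lemma 9 identifies these quotients. Theorem 1 is proved. ∎

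## 6. Proof of Theorem 2

Now $\Gamma$ is noncyclic, so $-1\in\Gamma$. We first treat commutative deformations by studying the boundary of a compactification, as Blanc [Bl] and Castellan [Ca] do.

**Lemma 10.** Let $k$ be algebraically closed, and let $\Gamma\subset SL_2(k)$ be a noncyclic finite group with $2|\Gamma|$ invertible in $k$. Let $Z,Z'$ be commutative $\mathbb N$-filtered $k$-algebras with associated graded algebra $k[x,y]^\Gamma$. Then every $k$-algebra isomorphism $Z\to Z'$ preserves the filtrations.

*Proof.* All degrees are even; divide them by $2$. Let $\mathcal R=\bigoplus_n(F_nZ)t^n$ be the Rees algebra. The surface $\operatorname{Proj}\mathcal R$ compactifies $\operatorname{Spec}Z$, with boundary $C=\{t=0\}=\mathbb P^1/\Gamma$.

The Cartier divisor $t=0$ in $\operatorname{Spec}\mathcal R$ is $k^2/\Gamma$. Away from the vertex it is smooth, and hence so is $\operatorname{Spec}\mathcal R$ along it. The group $\mathbb G_m$ acts freely on $(k^2\setminus0)/\Gamma$ outside three orbits, which correspond to the three branch points of $\mathbb P^1\to\mathbb P^1/\Gamma$. Each of these has a cyclic stabilizer of some order $m\geq2$ invertible in $k$.

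Taking slices, we see that $\operatorname{Proj}\mathcal R$ is smooth along $C$ except at three points. At each of them it is étale locally the quotient of $\mathbb A^2_{s,t}$ by a cyclic group of order $m$, with $C$ the image of $t=0$. The group acts faithfully on $t$, since $t$ has degree $1$. It acts faithfully on $s$, since its action on $t=0$ is generically free.

Take the Hirzebruch–Jung resolutions of these three singular points. We get a projective surface $Y\supset\operatorname{Spec}Z$, smooth along its boundary, with these properties:

- the boundary has simple normal crossings, and consists of $C$ with three nonempty chains attached by their ends;
- every boundary component other than $C$ has self-intersection at most $-2$;
- $\deg z=-\operatorname{ord}_Cz$ for $0\ne z\in Z$.

Construct $Y'$ and $C'$ in the same way. An isomorphism $Z\to Z'$ gives a birational map between $Y$ and $Y'$ that is an isomorphism off the boundaries. Resolve it by
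$$Y\xleftarrow{\ \pi\ }\widetilde Y\xrightarrow{\ \pi'\ }Y',$$
where both maps are sequences of blow-ups of boundary points, and $\widetilde Y$ has as few boundary components as possible.

Suppose $\pi'$ is not an isomorphism. The exceptional curve of its last blow-up has self-intersection $-1$ and meets at most two other boundary components. By minimality, $\pi$ does not contract it. So it is the strict transform of a boundary component of $Y$ with self-intersection at least $-1$, which must be $C$. But the strict transform of $C$ meets three other components, a contradiction.

Thus $\pi'$ is an isomorphism, and by symmetry so is $\pi$. The resulting isomorphism matches $C$ with $C'$, as these are the only components with three neighbours. Hence degrees are preserved. ∎

### Isomorphisms of quantizations are filtered

We pass to the centre in positive characteristic, a method used in type A in [Ti].

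Let $\phi:A\to A'$ be an isomorphism and let $0\ne a\in A$. By Theorem 1, we may assume both algebras come from the same $\Gamma$. Choose a finitely generated subring $B\subset\mathbb C$ containing $1/|\Gamma|$, the matrix entries of $\Gamma$, and the coefficients of $\lambda,\mu\in\mathbb C\Gamma$.

The $B$-form $H_B$ of $H$ has basis $x^iy^j\gamma$. The algebra $A_B=eH_Be$ is finitely generated, because $\operatorname{gr}A_B=B[x,y]^\Gamma$ is, and its formation commutes with base change. Enlarging $B$, we may assume that:

- $\phi$ restricts to an isomorphism $A_B\to A'_B$, and $a\in A_B$;
- the nonzero coefficients of $a$ and $\phi(a)$ in these bases are units.

Choose a homomorphism from $B$ to an algebraically closed field $k$ of characteristic $p>0$. We get an isomorphism $\phi_k:A_k\to A'_k$, and the degrees of $a$ and $\phi(a)$ do not change.

The coefficient of the identity element in $\lambda\in k\Gamma$ is $1/|\Gamma|\neq0$. A theorem of Etingof ([BFG, Appendix]; see [BC, §§2.3, 3.1, 3.3]) then says that the domain $A_k$ is finite over its centre, and that
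$$\operatorname{gr}Z(A_k)=k[x^p,y^p]^\Gamma.$$
The same holds for $A'_k$. By Lemma 10, with degrees divided by $p$, the map $\phi_k$ preserves degrees on the centres.

Let $\mathbb D$ be the quotient division algebra of $A_k$, of dimension $n^2$ over its centre. Both $\deg$ and $\deg\circ\phi_k$ extend to group homomorphisms $\mathbb D^\times\to\mathbb Z$, and they agree on the centre. By Wedderburn's factorization theorem, the reduced norm of $b\in\mathbb D^\times$ is a product of $n$ conjugates of $b$. Every homomorphism $v:\mathbb D^\times\to\mathbb Z$ therefore satisfies $n\,v(b)=v(\operatorname{Nrd}b)$. So the two homomorphisms coincide, and $\deg\phi(a)=\deg a$.

### The two groupoids

We first show that a filtered automorphism $\phi$ of a quantization, or of a commutative deformation, is determined by $\operatorname{gr}\phi$. Suppose $\operatorname{gr}\phi=1$ but $\phi\ne1$. The leading part of $\phi-1$ is then a nonzero derivation of $\mathbb C[x,y]^\Gamma$ of negative degree. It lifts to a $\Gamma$-invariant vector field on $\mathbb C^2\setminus0$, and so on $\mathbb C^2$. Having negative degree, this vector field is constant. That is impossible, since $-1\in\Gamma$.

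Let $\mathcal G$ be the group of graded Poisson automorphisms of $\mathbb C[x,y]^\Gamma$. Its elements lift to linear maps of the universal cover $\mathbb C^2\setminus0$, so $\mathcal G=N_{SL_2}(\Gamma)/\Gamma$. This group is $S_3$ for $D_4$, is $\mathbb Z/2$ for $D_n$ with $n\ge5$ and for $E_6$, and is trivial for $E_7$ and $E_8$. Its action on the irreducible representations of $\Gamma$ identifies it with the automorphism group of the Dynkin diagram.

We use the following results of Namikawa and Losev; see [Lo, §3, especially Theorem 3.4, Proposition 3.21 and Corollary 3.22]. Consider quantizations, or filtered Poisson deformations, together with an identification of the associated graded algebra with $\mathbb C[x,y]^\Gamma$. In both cases the isomorphism classes are parametrized by $\mathfrak h/W$; for quantizations the parametrization is $\lambda\mapsto\mathcal O^\lambda$. The two actions of $\mathcal G$ on $\mathfrak h/W$ obtained by changing the identification coincide.

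The normalizer of $\Gamma$ acts on $\mathbb C\langle x,y\rangle*\Gamma$ and fixes $xy-yx$. So, by (F1), this common action is the action by diagram automorphisms.

We have shown that in both settings every isomorphism is filtered and is determined by its associated graded map. Therefore $\phi\mapsto\operatorname{gr}\phi$ identifies the isomorphisms from the object with parameter $c\in\mathfrak h/W$ to the object with parameter $c'$ with
$$\{\gamma\in\mathcal G:\gamma c=c'\}.$$
Both groupoids are thus the action groupoid of $\mathcal G$ on $\mathfrak h/W$. This gives the automorphism groups and proves Castellan's conjecture in types D and E. Type A is proved in [Ca]. ∎
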